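# Diffusion limits for α-fair networks and MaxWeight-α switches, for every α

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kang, Kelly, Lee and Williams conjectured that the workload of a critically loaded α-fair bandwidth sharing network converges to a semimartingale reflecting Brownian motion in a cone. Shah and Wischik made the corresponding conjecture for the input-queued switch under MaxWeight-α. For α ≠ 1 these cones are curved and may have cusps. We prove the switch limit for every α > 0. We prove the bandwidth sharing limit for every α > 0 and every network, provided the limiting initial law does not charge the cusps. This proviso is automatic for an initially empty network, and for α ≥ 1 under the local traffic condition. A counterexample shows that it cannot be removed.

## 1. Introduction

### 1.1 Previous results

Multiplicative state space collapse holds for every α > 0, both for bandwidth sharing [KKLW] and for the switch [SW]. The diffusion limit for bandwidth sharing is Conjecture 5.1 of [KKLW]. For the switch conjecture see [KKLW, §5.6] and [C, §1].

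With several bottlenecks, the limits have been proved only when the workload cone is polyhedral. For α = 1 this was done in [KKLW] under a local traffic condition, by Ye and Yao [YY] under weaker conditions, and by Kang and Williams [KW] for the switch. Shah, Tsitsiklis and Zhong [STZ] proved full state space collapse for bandwidth sharing with α ≥ 1.

The main obstacle for α ≠ 1 is uniqueness of the limit, to which the theories of [TW], [DW] and [DI] do not apply. The best previous result is due to Costantini [C]. She proves uniqueness in piecewise $C^2$ cones, assuming independent normals, a spectral radius condition and the existence of suitable Lyapunov functions. She verifies these assumptions for a linear network with α ≥ 2 and restricted parameters, and leaves convergence open.

### 1.2 Results

Put $p=1/\alpha\in(0,\infty)$. Let $Q=\{q\in\mathbb R^d: g_j\cdot q\ge0,\ j\in J\}$ be a polyhedral cone with nonempty interior, with one inequality for each facet $Q_j=Q\cap g_j^\perp$. Let $a_i$, $i\in I$, be finitely many nonzero vectors that span $\mathbb R^d$ and satisfy $a_i\cdot q\ge0$ on $Q$. For weights $c_i>0$ set
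$$F(q)=\sum_i c_i(a_i\cdot q)^p a_i,\qquad D=F(Q),\qquad D_j=F(Q_j).\tag{1}$$

Write $Gy=\sum_j y_jg_j$ and $|y|=\sum_j y_j$ for $y\ge0$. A *semimartingale reflecting Brownian motion* (SRBM) is a continuous adapted $D$-valued process
$$X=X_0+B+GY.$$
Here $B$ is a Brownian motion for the filtration, with drift $\theta$ and nondegenerate covariance $\Gamma$. Each $Y_j$ is continuous, adapted and nondecreasing, starts at $0$, and increases only when $X\in D_j$.

A *cusp* is a point of $D$ at which $D$ has Lebesgue density zero. Let $\mathcal C$ be the set of cusps. The origin is never a cusp. Lemma 2 gives a finite linear test for cusps.

**Theorem 1.** *An SRBM exists for every initial law on $D$. Every SRBM satisfies $X_t\notin\mathcal C$ for all $t>0$, almost surely. If the initial law does not charge $\mathcal C$, it determines the law of $X$.*

**Bandwidth sharing.** We use the setting of [KKLW]. The resource–route incidence matrix $A$ has full row rank $d$ and no zero column. The flow count $N_i^r$ increases at rate $\nu_i^r$ and decreases at rate $\mu_i^r\Lambda_i(N^r)$. The allocation $\Lambda(n)$ vanishes on empty routes and maximizes
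$$\sum_{n_i>0}\kappa_in_i^\alpha\Lambda_i^{1-\alpha}/(1-\alpha)\quad\text{subject to }A\Lambda\le \mathbf C,$$
with logarithms when α = 1. Assume that $\nu^r\to\nu>0$, $\mu^r\to\mu>0$ and $r(A\rho^r-\mathbf C)\to\theta$, where $\rho_i^r=\nu_i^r/\mu_i^r\to\rho_i$. With $M^r=\operatorname{diag}\mu^r\to M$, put
$$\hat N^r(t)=N^r(r^2t)/r,\qquad \hat W^r=A(M^r)^{-1}\hat N^r.$$
In (1) take $g_j=e_j$, let $a_i$ be the columns of $A$, and let $c_i=\rho_i/(\mu_i\kappa_i^p)$. Let $\Gamma=2AM^{-1}\operatorname{diag}(\nu)M^{-1}A^T$. Define the lift on $D$ by $\Delta(F(q))_i=\rho_i(a_i\cdot q/\kappa_i)^p$.

**Theorem 2.** *Let α > 0. Suppose $\hat N^r(0)\Rightarrow\Delta(X_0)$, where $X_0\in D\setminus\mathcal C$ almost surely. Then $(\hat W^r,\hat N^r)\Rightarrow(X,\Delta(X))$, where $X$ is the SRBM started at $X_0$. Moreover, $\mathcal C$ is empty if α = 1, or if α > 1 and each resource has a route using only that resource (local traffic).*

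**The switch.** Let $m\ge2$. The $m\times m$ queue matrix evolves by
$$N^r(k+1)=[N^r(k)-\pi(k)]^++\xi^r(k),$$
where $\pi(k)$ is a permutation matrix maximizing $\pi\cdot N^r(k)^\alpha$. Powers are entrywise. The arrivals $\xi^r(k)\geq0$ are i.i.d. in $k$ and uniformly bounded. Their means satisfy $r(\lambda^r-\lambda)\to\theta_0$, where $\lambda$ is doubly stochastic with positive entries. Their covariances converge to $\Gamma_0$.

Let $\Pi$ be the orthogonal projection onto the $(2m-1)$-dimensional space $\mathbb H$ of matrices $(u_k+v_l)_{k,l}$. It records row and column sums. Assume $\Gamma=\Pi\Gamma_0\Pi$ is nondegenerate on $\mathbb H$, and put $\theta=\Pi\theta_0$. In (1) take $a_{kl}=g_{kl}=\Pi e_{kl}$ and $c_{kl}=1$. Then $Q$ consists of the nonnegative matrices in $\mathbb H$, and $F(q)=\Pi q^p$. Put $\Delta(F(q))=q^p$ and $\hat N^r(t)=N^r(\lfloor r^2t\rfloor)/r$.

**Theorem 3.** *For every α > 0 this cone has no cusps. If $\hat N^r(0)$ is deterministic and converges to $\Delta(x)$ with $x\in D$, then $(\Pi\hat N^r,\hat N^r)\Rightarrow(X,\Delta(X))$, where $X$ is the SRBM started at $x$.*

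**Theorem 4.** *There is a network with local traffic, twelve resources and α = 1/5 whose SRBM is not unique in law from a certain point $x_*$. There are deterministic initial states with $\hat N^r(0)\to\Delta(x_*)$ for which $\hat W^r$ does not converge in law.*

### 1.3 Method

We compare the largest and smallest resolvents over all SRBMs, by induction on the codimension of boundary strata. At a positive maximum, their difference must fall by at least about $r^\beta$ within distance $r$, where $\beta$ is the escape exponent of the tangent cone. The semimartingale property forces $\beta<1$. A Liouville theorem then shows that each resolvent is Hölder continuous there with an exponent greater than $\beta$, a contradiction.

Several ingredients have precedents. Killed chains on spheres and induction over faces come from [KwW] and [TW]. Replacing the Krein–Rutman theorem by a contraction argument follows [CK] and [C]. Extremal resolvents come from Krylov's selection method [SV, Ch. 12]. The blow-up and Liouville scheme is familiar in regularity theory, for example [Se]. Condition (A2) below is the weak map relation of oriented matroid theory, and the proof of (2) follows [St].

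The letters $c,C$ denote positive constants that may change from line to line.

## 2. Geometry

We first enlarge (1) to a class closed under taking tangents.

A *system* consists of finitely many vectors $a_i,g_j$, nonzero linear forms $b_i,h_j$, and closed convex polyhedral cones $Q_j$, possibly empty. Each index $i$ is either of *linear type*, with $\phi_i=b_i$, or of *power type*, with $\phi_i=\operatorname{sgn}(b_i)|b_i|^p$. If $p=1$, all indices are linear. Put
$$Q=\{q:h_j(q)\ge0\ \forall j\},\quad F=\sum_i\phi_ia_i,\quad D=F(Q),\quad D_j=F(Q_j).$$
We require the following.

* **(A1)** The $b_i$ have no common zero except $0$.
* **(A2)** If $\sum\lambda_ia_i+\sum\lambda_jg_j=0$ with $\lambda\ne0$, then $\sum\lambda_i'b_i+\sum\lambda_j'h_j=0$ for some $\lambda'\ne0$ whose entries are nonnegative multiples of the corresponding entries of $\lambda$.
* **(A3)** Some $q$ has $h_j(q)>0$ for all $j$. The forms $b_i$ of power type are nonnegative on $Q$.
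* **(A4)** $Q_j\subset Q\cap\ker h_j$, and $\dim(Q_j\cap Q_l)\le d-2$ for $j\ne l$.
* **(A5)** $D$ and the $D_j$ are invariant under dilations.

The data (1) form a system, with $b_i(q)=c_i^{1/p}a_i\cdot q$ and $h_j(q)=g_j\cdot q$.

**Lemma 1.** *Under (A1) and (A2), $F$ is a homeomorphism of $\mathbb R^d$. It is a smooth embedding on each relatively open convex set on which the power-type forms have constant sign.*

*Proof.* Consider the vectors $\lambda\in\mathbb R^I$ for which there is a $q$ such that each $\lambda_i$ is a nonnegative multiple of $b_i(q)$. They form a finite union of closed coordinate cones. No such $\lambda\neq0$ has $\sum\lambda_ia_i=0$, because the relation given by (A2) would be strictly positive at $q$. By compactness, $|\lambda|\le C|\sum\lambda_ia_i|$ for these vectors. In particular
$$|\phi(q)-\phi(\tilde q)|\le C|F(q)-F(\tilde q)|.\tag{2}$$
So $F$ is injective and proper, and is a homeomorphism by invariance of domain. On a set as in the statement, $\phi$ is a smooth immersion by (A1). By (2), so is $F$. ∎

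In particular, the interior $D^\circ$ is nonempty and connected.

Choose a finite set of linear forms that contains the $h_j$, the power-type $b_i$, and forms defining the $Q_j$. Call its sign classes *cells*. The *strata* are the images under $F$ of the cells in $\partial Q$. They are smooth manifolds partitioning $\partial D$. Let $\Sigma_k$ be the union of the strata of codimension at least $k$. It is closed, $\Sigma_1=\partial D$, and $\Sigma_{d+1}=\emptyset$. Near a point of a stratum of codimension $k$, the set $\Sigma_k$ coincides with that stratum.

A stratified system is *flat of codimension $k$* if $\Sigma_k$ is a linear subspace $V$ of codimension $k$, and $D$ and all $D_j$ are invariant under translation by $V$.

We say that sets $(D^n,D_j^n)$ *approach* $(D',D_j')$ if every limit point of every sequence $x_n\in D^n$ lies in $D'$, and likewise for each $j$.

Fix $x_0=F(q_0)$ in a stratum $S$ of codimension $k$, and let $V$ be the tangent space of $S$ at $x_0$. Let $J_0=\{j:h_j(q_0)=0\}$. Let $I_0$ be the set of power-type indices with $b_i(q_0)=0$, and let $I_1=I\setminus I_0$. Define
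$$U=\bigcap_{i\in I_0}\ker b_i\quad(p\le1),\qquad U=\bigcap_{i\in I_1}\ker b_i\quad(p>1),$$
and consider the condition

**(R)** *Some $e\in U$ has $h_j(e)>0$ for every $j\in J_0$ such that $h_j$ does not vanish identically on $U$.*

This condition depends only on the stratum.

**Lemma 2.** *There are closed sets $D',D_j'$, with $D_j'=\emptyset$ for $j\notin J_0$, that have the following properties. Let $r_n\to0$, let $s_n\to x_0$ in $S$, and put $D^n=(D-s_n)/r_n$ and $D_j^n=(D_j-s_n)/r_n$.*

1. *These sets approach $(D',D'_j)$, and each point of $D'$ is a limit of points of $D^n$.*
2. *If (R) holds, then $(D',D_j',g_j)_{j\in J_0}$ comes from a flat system of codimension $k$ with subspace $V$. Each compact subset of $(D')^\circ$ eventually lies in $(D^n)^\circ$.*
3. *If (R) fails, then $D'$ lies in a finite union of smooth submanifolds of positive codimension.*
4. *Some linear form $\ell$ is nonnegative on $D'$, vanishes on $V$, and satisfies $\ell(g_j)>0$ for $j\in J_0$.*

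*Consequently, $x_0$ is a cusp exactly when (R) fails.*

*Proof.* Let $E$ be the span of the cell of $q_0$. We choose a splitting $\mathbb R^d=U_0\oplus U_1$ with $E\subset U_1$. If $p\le1$, take $U_1=U$. If $p>1$, take $U_0=U$, which is possible because $U\cap E=\{0\}$ by (A1). Let $P_0,P_1$ be the projections, and set $L_r=r^{1/p}P_0+rP_1$.

*The limiting map.* For $i\in I_1$ write $d\phi_i(q_0)=k_ib_i$, where $k_i>0$. Define $b_i'=b_iP_0$, of power type, for $i\in I_0$. Define $b_i'=k_ib_iP_1$, of linear type, for $i\in I_1$. With $q_n=F^{-1}(s_n)$, the choice of $U$ gives
$$r_n^{-1}\big(\phi_i(q_n+L_{r_n}q)-\phi_i(q_n)\big)\longrightarrow\phi_i'(q)\tag{3}$$
locally uniformly in $q$. Discard the indices with $b_i'=0$, and put $F'=\sum\phi_i'a_i$.

Let $P$ be whichever of $P_0,P_1$ has range $U$. Up to a positive factor, $L_r$ equals $P+\varepsilon_r(1-P)$ with $\varepsilon_r\to0$. For $j\in J_0$ put $h_j'=h_jP$ if this is nonzero, and $h_j'=h_j$ otherwise. Each retained $b_i'$ is a limit of positive multiples of $b_iL_r$, and each $h_j'$ is a limit of positive multiples of $h_jL_r$.

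The primed forms satisfy (A2): compose a relation among the old forms with $L_r$, absorb these positive multiples, normalize the coefficients, and pass to a limit. They also satisfy (A1): the group of forms defining $U$ still has common kernel $U$, and the other group is unchanged on $U$ up to positive factors.

Thus $F'$ is a homeomorphism. By (3), the homeomorphisms $q\mapsto(F(q_n+L_{r_n}q)-s_n)/r_n$ converge locally uniformly to $F'$. By degree theory their inverses converge locally uniformly too.

*The limiting cones.* For a polyhedral cone $K$, the cones $L_r^{-1}K$ converge in the Kuratowski sense to
$$K^\sharp=(K\cap U)+(1-P)K.$$
Limit points lie in $K^\sharp$ because $K$ and $(1-P)K$ are closed. Conversely, for $u\in K\cap U$ and $v\in K$, apply $(P+\varepsilon_r(1-P))^{-1}$ to $u+\varepsilon_rv\in K$.

Let $\hat Q,\hat Q_j$ be the tangent cones of $Q,Q_j$ at $q_0$, with $\hat Q_j$ empty if $q_0\notin Q_j$. They agree with $Q-q_n$ and $Q_j-q_n$ in a fixed neighbourhood of $0$. Put $Q'=\hat Q^\sharp$, $Q_j'=\hat Q_j^\sharp$, $D'=F'(Q')$ and $D_j'=F'(Q_j')$. Part 1 follows.

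We have
$$\{h_j'>0\ \forall j\in J_0\}\subset Q'\subset\{h_j'\ge0\ \forall j\in J_0\}.$$
By (A3), the set on the left is nonempty exactly when (R) holds. If (R) fails, the convex cone $Q'$ lies in a hyperplane, and Lemma 1 gives part 3.

*Part 2.* If (R) holds, $Q'$ is the set on the right, and compact subsets of its interior eventually lie in $L_r^{-1}\hat Q^\circ$. Condition (A3) and the inclusions in (A4) pass to the limit. Condition (A5) holds because $F'L_s=sF'$ and $L_s$ preserves $Q'$ and each $Q_j'$.

Suppose $Q_j'\cap Q_l'$ has dimension $d-1$ for some $j\neq l$. Choose $e$ at which all the forms $h'$ are positive. The convex sets $L_r^{-1}\hat Q_j+\mathbb Re$ and $L_r^{-1}\hat Q_l+\mathbb Re$ then contain a common ball for small $r$. But a line parallel to $e$ meets the boundary of $L_r^{-1}\hat Q$ only once. So these two sets intersect in $L_r^{-1}(\hat Q_j\cap\hat Q_l)+\mathbb Re$, which has dimension at most $d-1$. This contradiction proves (A4).

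The primed cones are $E$-invariant, and the power-type $b_i'$ vanish on $E$. So $F'(q+e)=F'(q)+F'(e)$ for $e\in E$, and $F'(E)=V$. Stratify using forms whose common kernel is $E$. The resulting system is flat.

*Part 4.* For $i\in I_0$ we have $b_i\ge0$ on $\hat Q$. By (3), $D'$ lies in the polyhedral cone
$$K=\Big\{\sum_{I_0}\lambda_ia_i+\sum_{I_1}k_ib_i(q)a_i:\ \lambda\ge0,\ q\in\hat Q\Big\}.$$
Suppose an element of $K$ plus a convex combination of the $g_j$, $j\in J_0$, is zero. Apply (A2) for the original system. Evaluate the resulting relation at the corresponding $q$. All terms are nonnegative, so its coefficients on $I_1$ vanish. Evaluating at an interior point of $\hat Q$ shows that the other coefficients vanish too, which is impossible.

Hence $K$ is strictly separated from $-\operatorname{conv}\{g_j:j\in J_0\}$. This gives $\ell$, which vanishes on $V$ because $V\subset D'$. ∎

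## 3. Compactness, existence and cusps

### 3.1 Deterministic estimates

A *path* in $(D^n,D_j^n)$ is a càdlàg function $x=x(0)+z+Gy$ with values in $D^n$. Here $z(0)=0$, $y$ is nondecreasing from $0$, and $dy_j$ is carried by $\{t:x(t)\in D_j^n\}$.

**Lemma 3.** *Let $(D^n,D^n_j)$ approach a translate of a system. Consider paths on $[0,t_n]$ such that $x^n(0)$ is bounded, $\sup|z^n|\to0$, and the largest jump of $y^n$ tends to $0$. Then $y^n(t_n)\to0$.*

*Proof.* Translate so that the limit is a system. Suppose $|y^n(t_n)|\ge\varepsilon>0$, and use $|y^n|$ as the time parameter. A subsequence converges uniformly on $[0,\varepsilon]$ to a continuous path $x=x(0)+Gy$ of the system, with $|y(s)|=s$.

Let $q=F^{-1}(x)$. Near a time at which $J_*=\{j:h_j(q)=0\}$ has the least cardinality, this set is constant. So for some $s<t$,
$$\sum_i\big(\phi_i(q(t))-\phi_i(q(s))\big)a_i-\sum_{J_*}\big(y_j(t)-y_j(s)\big)g_j=0$$
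is a nontrivial relation. Apply (A2). Evaluation at $q(t)-q(s)$ shows that the coefficients of the $b_i$ vanish. What remains is a nontrivial relation among the $h_j$ with coefficients of one sign, contradicting (A3). ∎

If $x_0\in\partial D\setminus\mathcal C$, then every continuous path satisfies
$$|y(t)|+\sup_{s\le t}|x(s)-x_0|\le C_{x_0}\Big(|x(0)-x_0|+\sup_{s\le t}|z(s)|\Big).\tag{4}$$
Otherwise there are paths for which $r_n=|y^n(t_n)|$ exceeds $n$ times the bracket. Along a subsequence, $(D-x_0)/r_n$ approaches either the tangent system, if $r_n\to0$, or a translate of $D$. The rescaled paths contradict Lemma 3.

### 3.2 An invariance principle

**Lemma 4.** *Let $X^r=X^r(0)+B^r+GY^r$, with $X^r(0)$ tight, $B^r$ C-tight, and $Y^r$ nondecreasing from $0$. For each $t_*$ put $R_r=1\vee\sup_{t\le t_*}|X^r(t)|$. Suppose there are $\delta_r\to0$ in probability such that, on $[0,t_*]$:*

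* *$X^r$ is a path in the $\delta_rR_r$-neighbourhoods of $(D,D_j)$;*
* *the jumps of $Y^r$ are at most $\delta_rR_r$.*

*Then $(X^r,Y^r)$ is C-tight, and every limit is a path in $(D,D_j)$.*

*Suppose also that $B^r$ converges to a $(\theta,\Gamma)$ Brownian motion, and that $B^r(t)-\theta t$ is, up to a vanishing error, a martingale for a filtration to which $X^r,Y^r$ are adapted, with second moments bounded in $r$. Then every limit is an SRBM.*

*Proof.* If $R_r$ is not tight, there are sample paths with $R_r\to\infty$, $\delta_r\to0$ and $|X^r(0)|+\sup|B^r|$ bounded. Dividing them by $R_r$ contradicts Lemma 3. So $R_r$ is tight.

Lemma 3, applied on short time intervals, now gives C-tightness. The path conditions pass to locally uniform limits. Under the additional assumptions, the limit $B(t)-\theta t$ is a martingale for the filtration of $(X,Y)$. Its quadratic variation is $\Gamma t$, so Lévy's theorem applies. ∎

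**Existence for (1).** The function $\Psi(q)=\sum c_i|a_i\cdot q|^{p+1}/(p+1)$ is strictly convex and superlinear, with gradient $F$ on $Q$. Let $\mathsf p(w)=F(q)$, where $q$ minimizes $\Psi(q)-w\cdot q$ over $Q$. The map $\mathsf p$ is continuous and positively homogeneous, and is the identity on $D$.

The Kuhn–Tucker conditions give $\mathsf p(w)=w+Gy$ with $y\ge0$, where $y_j>0$ only if $\mathsf p(w)\in D_j$. Also $|y|\le C|Gy|$, since $Q$ has an interior point. If $w=x+\xi$ with $x\in D$, it follows that $|y|=o(1)(1+|x|)$ uniformly in $x$ as $\xi\to0$.

So Lemma 4 applies to the scheme that adds a Brownian increment and applies $\mathsf p$ at each multiple of $1/r$. This proves the existence statement in Theorem 1.

By Girsanov's theorem, it suffices to prove the other statements for $\theta=0$. We assume this until the end of Section 5. Lemma 3 and (4) give the following in the same way.

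**(B)** *Let $x_0\in\partial D\setminus\mathcal C$ and $r_n\to0$. If $X^n$ are SRBMs and $(X_0^n-x_0)/r_n\to x$, then the processes $(X^n_{r_n^2t}-x_0)/r_n$ are tight. Every limit is an SRBM of the tangent system started at $x$.*

In particular, existence from every point is inherited by tangent systems. From now on we consider only systems with this property.

Let $\mathcal P(x)$ be the set of laws of $(X,Y)$ for SRBMs started at $x$. By Lemma 4, $\bigcup_{x\in K}\mathcal P(x)$ is compact when $K$ is compact. These laws are defined by path constraints and a martingale problem. They are therefore stable under conditioning and concatenation at stopping times, and admit Borel selections [SV, Chs. 6 and 12].

### 3.3 The boundary and the cusps

**Lemma 5.** *Let $N$ be a finite union of smooth submanifolds of positive codimension, and let $L,\eta>0$. There is an open set $O\supset N$ such that*
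$$\mathbb E\int_0^\tau\mathbf 1_O(X_t)\,dt\le\eta$$
*for every continuous semimartingale $X=X_0+B+GY$ with $Y$ nondecreasing from $0$, and every stopping time $\tau\le L$ with $|Y_\tau|\le L$.*

*Proof.* Cover $N$ by countably many sets $\{\varphi_m=0,\ |\nabla\varphi_m|>1\}$ with $\varphi_m\in C_c^2$. By Tanaka's formula, the local times of $\varphi_m(X)$ at $\tau$ have expectations bounded in terms of $m$ and $L$. By the occupation formula, the expected time spent in $\{|\varphi_m|<\varepsilon_m,\ |\nabla\varphi_m|>1\}$ is at most $C_m\varepsilon_m$. Choose $\sum C_m\varepsilon_m\le\eta$ and take the union of these sets. ∎

Thus every SRBM spends zero time on $\partial D$. We need a uniform consequence.

**(H)** *Let $K\subset O\subset D$, with $K$ compact and $O$ relatively open, and let $\varepsilon>0$. There is a compact $K'\subset O\cap D^\circ$ such that every SRBM started in $K$ enters $K'$ before time $1$ and before leaving $O$, with probability at least $1-\varepsilon$.*

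To see this, exhaust $O\cap D^\circ$ by relatively compact open sets. The corresponding events are open, and their union has probability one under each law. Now use compactness of the set of laws.

**Proposition 6.** *Almost surely, $X_t\notin\mathcal C$ for all $t>0$.*

*Proof.* Let $S$ be a stratum of cusps and $x_0\in S$. Use the notation of Lemma 2, with $|\ell|=1$, and write $|x|_V=\operatorname{dist}(x,V)$. For $y\ge0$ supported on $J_0$ we have $\ell(Gy)\ge c_1|y|$ and $|Gy|\le c_2|y|$. So if $x\in D'$ and $|x|_V=1$, then
$$|x+Gy|_V\ge\max(1-c_2|y|,\ c_1|y|)\ge 2/R,\qquad R:=2(c_1+c_2)/c_1.\tag{5}$$

We claim that $x_0$ has a neighbourhood in which every SRBM started at distance $r>0$ from $S$ reaches distance $Rr$ before distance $r/R$, with probability at least $2/3$.

Take any starting points tending to $x_0$, at distances $r_n>0$ from $S$. Rescale diffusively by $r_n$ about the nearest points of $S$. Along a subsequence, the rescaled processes $X^n$ have $X_0^n\to x\in D'$ with $|x|_V=1$. The rescaled distance to $S$ converges locally uniformly to $|\cdot|_V$.

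Let $\tau_n$ be the time at which $|Y^n|$ reaches $2R/c_1$. Until $\tau_n\wedge1\wedge\inf\{t:|B_t^n|=1\}$, the process $X^n$ is bounded. For large $n$ it therefore stays in any given open neighbourhood of $D'$ until that time. Lemma 2(3) and Lemma 5 give $\tau_n\to0$ in probability.

Hence $X^n=x+GY^n+o(1)$ on $[0,\tau_n]$, in probability, and only indices in $J_0$ push. By (5), with probability tending to one the rescaled distance stays above $1/R$ and ends above $R$. This proves the claim.

In this neighbourhood, sample the distance to $S$ each time it changes by a factor $R$. Its logarithm dominates a random walk with positive drift, so it cannot tend to $-\infty$. Thus an SRBM started off $S$ cannot hit $S$ before leaving the neighbourhood. Countably many such neighbourhoods cover $S$, and the rational times at which $X\in D^\circ$ are dense. The proposition follows. ∎

### 3.4 Extremal resolvents

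Let $O$ be either $D$ or a bounded relatively open subset, and let $\zeta$ be its exit time. We choose a continuous killing rate $\chi:D\to[0,\infty]$ as follows. If $O=D$, put $\chi=0$.

If $O$ is bounded, Lemma 3 and (4) provide an increasing homeomorphism $\omega$ of $[0,\infty)$ such that, for continuous paths started in $\overline O$,
$$\sup_{s\le t}|z(s)|\le t^{1/3}\quad\Longrightarrow\quad|x(t)-x(0)|\le\omega(t).$$
Put $\chi(x)=1/\omega^{-1}(\operatorname{dist}(x,D\setminus O))$. Almost surely on $\{\zeta<\infty\}$, we have $\chi(X_{\zeta+s})\ge1/s$ for small $s$. Thus $\int_0^t\chi(X_s)ds$ is finite for $t<\zeta$ and infinite for $t>\zeta$.

For $\lambda>0$ and bounded Lipschitz $f$, set
$$\Phi_t=\lambda t+\int_0^t\chi(X_s)\,ds,\qquad \mathcal J=\int_0^\infty e^{-\Phi_t}f(X_t)\,dt.$$
The functional $\mathcal J$ is continuous at almost every path of every SRBM. This follows from uniform convergence before $\zeta$ and Fatou's lemma after $\zeta$.

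Let $\overline u(x)$ and $\underline u(x)$ be the maximum and minimum of $\mathbb E\mathcal J$ over $\mathcal P(x)$. By compactness, $H=\overline u-\underline u\geq0$ is bounded and upper semicontinuous. It vanishes off $O$. For either extremum $u$, any law attaining it, and any stopping time $\tau$, conditioning and concatenation give
$$u(x)=\mathbb E\Big[\int_0^\tau e^{-\Phi_t}f(X_t)\,dt+e^{-\Phi_\tau}u(X_\tau)\Big].\tag{6}$$

**(U)** *If $H=0$ on $D\setminus\mathcal C$ for all $\lambda$ and $f$, then the law of $X$ stopped at $\zeta$ is unique from each $x\notin\mathcal C$.*

Indeed, Laplace inversion and left continuity determine the law of $X_t$ weighted by $\exp(-\int_0^t\chi)$. Conditioning and Proposition 6 determine the weighted finite-dimensional laws. The weight is a functional of $X$ that is positive on $\{t<\zeta\}$, so it can be divided out there.

## 4. Flat systems

Let the system be flat of codimension $k\ge2$, with subspace $V$. Let $\sigma$ be the hitting time of $V$, and let $\tau_r$ be the hitting time of the level $\{|x|_V=r\}$.

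*Throughout this section, assume that the law $\mathbb P_x$ of $X$ stopped at $\sigma$ is unique for each $x\notin\mathcal C$.* By Proposition 6, these laws form a strong Markov family. They respect scaling and translation by $V$.

By (H), any SRBM started in $\{|x|_V\le1\}$ reaches level $1$ by time $2$ with probability at least $c$. Iteration, scaling and (4) give
$$\mathbb E\tau\le Cr^2,\qquad \mathbb E|Y_\tau|+\mathbb E|X_\tau-x_0|\le Cr\tag{7}$$
whenever $x_0\in V$, $|X_0-x_0|\le r$ and $\tau\le\tau_r$.

Let $\Theta=\{z\in V^\perp\cap(D\setminus\mathcal C):|z|=1\}$. Extend bounded Borel functions on $\Theta$ so that they are invariant under dilations and under translation by $V$. Define
$$Tf(z)=\mathbb E_z[f(X_{\tau_2});\ \tau_2<\sigma],\qquad z\in\Theta.$$
Then $T^n1(z)=\mathbb P_z(\tau_{2^n}<\sigma)$. Let $\|\cdot\|$ be the supremum norm on $\Theta$, and let $\operatorname{gap}(f)$ be the distance from $0$ to $[\inf f,\sup f]$.

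**Proposition 7.** *There are $0\le\beta<\beta'<1$ such that*
$$c\,2^{-n\beta}\le T^n1\le C\,2^{-n\beta},\tag{8}$$
$$\|T^nf\|\le C\,2^{-n\beta'}\|f\|+C\operatorname{gap}(T^nf).\tag{9}$$

*Proof.* *A weak Harnack inequality.* Let $0\le f\le1$. The function $x\mapsto\mathbb E_x[f(X_{\tau_2});\tau_2<\sigma]$ is harmonic for $B$ on $D^\circ\cap\{|x|_V<2\}$. This set is connected, because $D^\circ$ is a connected cone. Apply (H) with $K=\overline\Theta$ and $O=D\cap\{0<|x|_V<2\}$, and then the interior Harnack inequality on $K'$. We obtain $T1\ge c_0>0$ and, for every $\varepsilon>0$,
$$\sup Tf\le\varepsilon+C_\varepsilon\inf Tf.$$
So there is $\delta\in(0,1)$ such that
$$0\le f\le1,\quad \sup Tf\ge c_0/2\quad\Longrightarrow\quad\inf Tf\ge\delta.\tag{10}$$

*Proof of (8).* Put $s_n=\|T^n1\|$ and $f_n=T^n1/s_n$. Since $Tf_n=T^n(T1)/s_n\ge c_0f_n$, (10) gives $f_{n+1}\ge Tf_n\ge\delta$. Hence $\delta s_ns_m\le s_{n+m}\le s_ns_m$. Fekete's lemma gives (8) for some finite $\beta\ge0$.

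*Proof of (9).* Suppose $aT^n1\le g\le bT^n1$ with $a<b$. The functions
$$\frac{g-aT^n1}{(b-a)s_n},\qquad\frac{bT^n1-g}{(b-a)s_n}$$
are nonnegative and sum to $f_n$. So (10) applies to one of them, and its image under $T$ is at least $\delta\ge\delta Tf_n$. Thus $a'T^{n+1}1\le Tg\le b'T^{n+1}1$ with $b'-a'=(1-\delta)(b-a)$.

By iteration, $aT^n1\le T^nf\le bT^n1$ for some $a,b$ with $b-a\le2(1-\delta)^n\|f\|$. Since $T^n1\ge\delta s_n$,
$$\|T^nf\|\le(b-a)s_n+\delta^{-1}\operatorname{gap}(T^nf).$$
This proves (9) for some $\beta'>\beta$. We may decrease $\beta'$, so it remains to prove $\beta<1$.

*Proof that $\beta<1$.* The set $D$ is a closed $V$-invariant cone other than $\mathbb R^d$. So some unit vector $z\in V^\perp$ has $\operatorname{dist}(z,D)\ge3\eta$, with $0<\eta<1/4$. As $k\ge2$, any unit vector $x\in V^\perp$ is joined to $z$ by an arc of the unit sphere of $V^\perp$. With probability at least $c$, the path $x+B$ follows this arc within distance $\eta$. On that event $|GY|$ reaches $\eta$ before $X$ leaves $\{1/2<|x|_V<2\}$.

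By scaling, from level $2^{-m}$ the expected increase of $|Y|$ before leaving the shell $\{2^{-m-1}<|x|_V<2^{-m+1}\}$ is at least $c2^{-m}$.

Take any SRBM started at $0$. For $m\geq1$, let $\mathcal N_m$ count the excursions from $V$ that reach level $2^{-m}$ before $\tau_1$. Each goes on to level $1$ with conditional probability at most $s_m$, and one of them does so. Hence $\mathbb E\mathcal N_m\ge1/s_m$. Each point lies in at most two shells, so (7) and (8) give
$$\infty>\mathbb E|Y_{\tau_1}|\ge c\sum_m2^{m\beta}2^{-m}.$$
Therefore $\beta<1$. ∎

**Proposition 8.** *The law of the unstopped SRBM is unique from each $x\notin\mathcal C$.*

*Proof.* Use §3.4 with $O=D$. By translation invariance, each $u\in\{\overline u,\underline u\}$ is Lipschitz in the directions of $V$. Fix $x_0\in V$ and put $w_m(z)=u(x_0+2^{-m}z)-u(x_0)$ on $\Theta$.

Apply (6) from $x_0+2^{-m-1}z$ at time $\sigma\wedge\tau_{2^{-m}}$, and from $x_0$ at time $\tau_{2^{-m}}$. Using (7) and Proposition 6, we get
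$$\|w_{m+1}-Tw_m\|\le C2^{-m},\qquad\operatorname{gap}(w_m)\le C2^{-m}.$$
Hence $\|w_{m+n}-T^nw_m\|\le C2^{-m}$, and (9) gives
$$\|w_{m+n}\|\le C2^{-n\beta'}\|w_m\|+C2^{-m}.$$
Fix $\gamma\in(\beta,\beta')$ and choose $n$ with $C2^{-n\beta'}\le2^{-n\gamma}$. Since $\gamma<1$, iteration gives $\|w_m\|\le C2^{-m\gamma}$, uniformly in $x_0$.

Let $H_*=\sup_VH$. Uniqueness up to $\sigma$ and (6) give $H(x)\le H_*\mathbb E_xe^{-\lambda\sigma}$ for $x\notin\mathcal C$. On level $1$ we have $\mathbb E_x[1-e^{-\lambda\sigma}]\ge c$, by (H). With (8) this yields, for $z\in\Theta$,
$$H(x_0)\le H(x_0+2^{-m}z)+C2^{-m\gamma}\le H_*(1-c2^{-m\beta})+C2^{-m\gamma}.$$
Take the supremum over $x_0$. Then $cH_*2^{-m\beta}\le C2^{-m\gamma}$ for all $m$, so $H_*=0$. Now (U) applies. ∎

## 5. Proof of uniqueness in Theorem 1

We prove the following by induction on $k$, for all stratified systems at once.

**(U$_k$)** *From each $x\notin\mathcal C$, the law of $X$ stopped on hitting $\Sigma_k$ is unique.*

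Since $\Sigma_{d+1}$ is empty, (U$_{d+1}$) and conditioning on $X_0$ complete the proof of Theorem 1.

Near a point of a stratum of codimension one, $D$ is one side of a smooth hypersurface. By (A4), at most one direction $g_j$ is allowed there. By Lemma 2(4), it points strictly inward. In linear coordinates with $g_j$ as an axis, the equation is a one-dimensional Skorokhod problem with a continuous moving barrier. So $B$ determines $X$ until $\Sigma_2$ is hit. This proves (U$_2$).

Assume (U$_k$) with $k\ge2$. Use §3.4 with $O=\{x\in D\setminus\Sigma_{k+1}:|x|<L_0\}$, for arbitrary $L_0$. By (U), it suffices to show that $H=0$ off $\mathcal C$.

Let $\sigma$ be the hitting time of $\Sigma_k$. Consider the union of $\Sigma_{k+1}$ and the non-cusp strata of codimension $k$. This set is closed, so $H$ attains a maximum $H_*$ on it. By (U$_k$), (6) and Proposition 6,
$$H(x)\le H_*\,\mathbb E_xe^{-\lambda\sigma},\qquad x\notin\mathcal C.\tag{11}$$

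Suppose $H_*>0$. It is then attained at a point $x_0\in O$ of a non-cusp stratum of codimension $k$. The tangent system $D'$ at $x_0$ is flat, and (U$_k$) holds for it. So Propositions 7 and 8 apply to $D'$. Let $\beta<\beta'$ be its exponents and $\mathcal C'$ its set of cusps. We prove two claims for every $\gamma\in(\beta,\beta')$.

**Claim 1.** There are points $x_n\to x_0$ in $D^\circ$ with $H(x_0)-H(x_n)\ge c|x_n-x_0|^\gamma$.

**Claim 2.** For $u\in\{\overline u,\underline u\}$, we have $|u(x)-u(x_0)|\le C|x-x_0|^\gamma$ on $D$.

Using a smaller exponent in Claim 1 than in Claim 2 gives a contradiction. Hence $H_*=0$, and (11) finishes the induction.

### Proof of Claim 1

Fix an open ball $K_0$ with closure in $(D')^\circ\cap\{|x|_V<1\}$. From $\overline{K_0}$, the tangent SRBM reaches level $2^n$ before $V$ with probability at least $c2^{-n\beta}$, by (8). By (H), connectedness and scaling, it then enters $2^nK_0+V$ before $V$ with probability at least $c$. Choose $R=2^n\geq2$ so large that the product of these bounds exceeds $R^{-\gamma}$.

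Put $V_L=\{v\in V:|v|<L\}$. The events of entering $RK_0+V_L$ before $V$ are open and increase with $L$. By compactness, for some $L$ their probability exceeds $R^{-\gamma}$ from every point of $\overline{K_0}$. Let $K=K_0+V_L$. By translation invariance, from every point of $\overline K$ the tangent SRBM enters $RK$ before $V$ with probability greater than $R^{-\gamma}$.

This event is open, and the rescalings of $\Sigma_k$ at $x_0$ approach $V$. So by (B), for all sufficiently small $r$, every SRBM started in $x_0+r\overline K$ enters $x_0+rRK$ before $\sigma$ with probability at least $R^{-\gamma}$.

Let $m(r)$ be the infimum of $\mathbb E_x[1-e^{-\lambda\sigma}]$ over $x_0+r\overline K$. For small $r$ this set is a compact subset of $D^\circ$, so $m(r)>0$. The strong Markov property gives $m(r)\ge R^{-\gamma}m(Rr)$. Thus $m(r_0R^{-n})\ge cR^{-n\gamma}$ for a fixed small $r_0$. The claim follows from (11). ∎

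### Proof of Claim 2

Let $\operatorname{osc}(r)=\sup\{|u(x)-u(x_0)|:x\in D,\ |x-x_0|\le r\}$, and suppose $r^{-\gamma}\operatorname{osc}(r)$ is unbounded. Choose $r_n\ge1/n$ at which this ratio is at least half its supremum over $[1/n,\infty)$. Then $r_n\to0$ and $r_n^{-\gamma}\operatorname{osc}(r_n)\to\infty$. On $D^n=(D-x_0)/r_n$ define
$$u_n(x)=\frac{u(x_0+r_nx)-u(x_0)}{\operatorname{osc}(r_n)}.$$
These functions satisfy
$$u_n(0)=0,\qquad\sup_{|x|\le1}|u_n(x)|=1,\qquad|u_n(x)|\le2(1\vee|x|)^\gamma.\tag{12}$$

The killing rate is bounded near $x_0$. So (6), (4) and Doob's inequality give $|u(x)-\mathbb Eu(X_t)|\le C(t+|x-x_0|^2)$ under an optimal law. For the rescaled optimal processes this becomes
$$|u_n(x)-\mathbb Eu_n(X^n_t)|\le\varepsilon_n(t+|x|^2),\qquad\varepsilon_n=Cr_n^2/\operatorname{osc}(r_n)\to0.\tag{13}$$

*The limit.* Apply (6) at the exit time of a ball compactly contained in $(D')^\circ$. In that ball, $u_n$ differs by $o(1)$ from a uniformly bounded harmonic function. So a subsequence converges locally uniformly on $(D')^\circ$ to a function $v$.

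Let $x_n\in D^n$ converge to $x\in D'$. By (B), a further subsequence of the optimal processes converges to a tangent SRBM $X$ started at $x$. For almost every $t$, we have $X_t\in(D')^\circ$ almost surely. Bounds (4) and (12) give uniform integrability. Hence (13) gives, along that subsequence,
$$u_n(x_n)\longrightarrow\mathbb Ev(X_t)\quad\text{for almost every }t.\tag{14}$$

If $x\notin\mathcal C'$, the law of $X$ is unique by Proposition 8. The limit in (14) then depends only on $x$, and we call it $v(x)$. Convergence along every approximating sequence implies that this extension is continuous on $D'\setminus\mathcal C'$. It satisfies $v(0)=0$ and the growth bound in (12). By continuity and Proposition 6, $v(x)=\mathbb E_xv(X_t)$ for all $t$. The Markov property makes $v(X)$ a continuous martingale.

*Invariance along $V$.* Fix $e\in V$ and $t>0$. The process $X_s+(1-s/t)e$, $s\le t$, is an SRBM from $x+e$ with drift $-e/t$, and it ends at $X_t$. Girsanov's theorem and uniqueness give $v(x+e)=\mathbb E_x[Z_tv(X_t)]$, where
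$$\mathbb E(Z_t-1)^2=\exp(e^T\Gamma^{-1}e/t)-1.$$
By Cauchy–Schwarz, (4) and (12), $|v(x+e)-v(x)|=O(t^{(\gamma-1)/2})$ as $t\to\infty$. Since $\gamma<1$, the function $v$ is $V$-invariant. In particular $v=0$ on $V$, and $|v(x)|\le2(1\vee|x|_V)^\gamma$.

*The Liouville step.* For $r>0$ put $v_r(z)=v(rz)$ on $\Theta$. Optional stopping gives $v_r=T^nv_{2^nr}$. It also gives $\mathbb E_0v(X_{\tau_r})=0$, so $\operatorname{gap}(v_r)=0$. By (9),
$$\|v_r\|\le C2^{-n\beta'}(1\vee2^nr)^\gamma\longrightarrow0.$$
Thus $v=0$. Now (14), which also holds when $x\in\mathcal C'$, shows that $u_n(x_n)\to0$ for every bounded sequence $x_n\in D^n$. This contradicts (12), and completes the proof of Theorem 1. ∎

## 6. The diffusion limits

We use the known multiplicative state space collapse theorems in the following form. Under the assumptions of Theorem 2 or Theorem 3, for every $t_*$,
$$\frac{\sup_{t\le t_*}\operatorname{dist}(\hat N^r(t),\Delta(D))}{1\vee\sup_{t\le t_*}|\hat N^r(t)|}\longrightarrow0\quad\text{in probability}.\tag{15}$$

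For bandwidth sharing, this is [KKLW, Theorem 5.1], with the invariant manifold identified in Theorem 4.1 there.

For the switch, it is [SW, Theorem 7.1]. By [SW, §5], the invariant states are the $n\geq0$ with $\lambda\cdot n^\alpha=\max_\pi\pi\cdot n^\alpha$. Our $\lambda$ is a strictly positive convex combination of all permutation matrices. So this condition says that all permutations have equal weight, that is, $n^\alpha\in Q$.

In both models, the norm of a nonnegative state is comparable to the norm of its workload.

### Proof of Theorem 2

We have $\hat W^r=\hat W^r(0)+B^r+Y^r$, where
$$Y^r(t)=r\int_0^t\big(\mathbf C-A\Lambda(\hat N^r(s))\big)ds,\qquad B^r(t)=A(M^r)^{-1}Z^r(t)+r(A\rho^r-\mathbf C)t.$$
Here $Z^r$ is the martingale part of $\hat N^r$. Its jumps have size $1/r$. Its predictable covariation is diagonal, with entries $\int_0^t(\nu_i^r+\mu_i^r\Lambda_i(\hat N^r))ds$. Since $\Lambda$ is bounded, $B^r$ is C-tight.

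We show that capacity is unused only near the corresponding face. By [KKLW, Proposition 2.1], for each $n$ there is $\varpi\ge0$ with $\varpi\cdot(\mathbf C-A\Lambda(n))=0$ and
$$\Lambda_i(n)=\rho_i(\eta_i/\xi_i)^p\quad(n_i>0),\qquad\text{where }\xi=A^T\varpi,\quad\eta_i=\kappa_i(n_i/\rho_i)^\alpha.$$

Let $n\to\Delta(F(q))$ with $q\ge0$, so that $\eta\to A^Tq$. We have $(\varpi-q)\cdot(\mathbf C-A\Lambda(n))\le0$ and $\mathbf C=A\rho$. Therefore
$$\sum_i(\xi_i-\eta_i)(\rho_i-\Lambda_i(n))\le C|\eta-A^Tq|\longrightarrow0.$$
If $\xi_i=0$, then $\eta_i=0$. Otherwise the $i$th term is $\rho_i(\xi_i-\eta_i)(1-(\eta_i/\xi_i)^p)\ge0$. Since $\eta$ is bounded, $\xi-\eta\to0$. Full row rank gives $\varpi\to q$. In particular, if resource $j$ has unused capacity along the sequence, then $q_j=0$.

By compactness, for each $\varepsilon>0$ there is therefore $\delta>0$ with the following property. If $|n|\le1$, $\operatorname{dist}(n,\Delta(D))\le\delta$, and resource $j$ has unused capacity, then $\operatorname{dist}(AM^{-1}n,D_j)\le\varepsilon$.

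The allocation is invariant under dilation of $n$. So (15) verifies the first hypotheses of Lemma 4, and $\hat W^r$ is C-tight. Then $\hat N^r/r\to0$, which gives $\mu_i^r\int_0^t\Lambda_i(\hat N^r)ds\to\nu_it$. By the martingale central limit theorem, $B^r$ converges to a $(\theta,\Gamma)$ Brownian motion.

Lemma 4 and Theorem 1 give $\hat W^r\Rightarrow X$. Joint convergence follows from (15) and continuity of $\Delta$.

Finally, if α = 1 then $U=\mathbb R^d$, and (R) holds. If α > 1 and local traffic holds, each $h_j$ with $j\in J_0$ is a multiple of some $b_i$ with $i\in I_0$. It therefore vanishes on $U$, and (R) holds again. ∎

### Proof of Theorem 3

The matrix with entries $\mathbf 1_{k'\ne k}+\mathbf 1_{l'\ne l}$ lies in $Q$ and vanishes only at $(k,l)$. So the $m^2$ constraints define distinct facets, as (1) requires.

For α ≥ 1, condition (R) holds as above. Let α < 1. The zero set of $q_0=(u_k+v_l)\in\partial Q$ is the rectangle $\operatorname{argmin}u\times\operatorname{argmin}v$. The space $U$ consists of the matrices in $\mathbb H$ supported on this rectangle.

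If the rectangle misses both a row $k_0$ and a column $l_0$, the identity $q_{kl}=q_{kl_0}+q_{k_0l}-q_{k_0l_0}$ gives $U=\{0\}$. Otherwise the indicator of the rectangle lies in $U$ and can serve as $e$. So (R) always holds.

Every permutation matrix has projection $\Pi\lambda$. Hence $\Pi\hat N^r=\Pi\hat N^r(0)+B^r+GY^r$, where $Y^r$ is the scaled unused service and
$$B^r(t)=r^{-1}\sum_{k<\lfloor r^2t\rfloor}\Pi(\xi^r(k)-\lambda).$$
Donsker's theorem applies to $B^r$. The jumps of $Y^r$ are $O(1/r)$, and $\hat N_{kl}^r=O(1/r)$ whenever $Y_{kl}^r$ jumps. A point of $\Delta(D)$ whose $(k,l)$ entry is zero projects into $D_{kl}$. So (15), compactness and homogeneity verify the hypotheses of Lemma 4. Theorem 1 and (15) finish the proof. ∎

## 7. Proof of Theorem 4

The resources are $a^+,a^-,a^0$ for $a\in\mathbb Z/4$. The routes are:

* the twelve singletons;
* the four sets $\{a^+,a^-,a^0\}$;
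* the eight sets $\{a^\pm\}\cup\{(a-1)^+,(a-1)^-,(a+1)^+,(a+1)^-\}$.

Take all $\nu_i^r,\mu_i^r,\kappa_i$ equal to $1$, $\mathbf C=A\mathbf 1$ and $p=5$. Then $\theta=0$ and $\Gamma=2AA^T$. Let $x_*=F(q_*)$, where $q_*$ equals $1$ at each $a^0$ and $0$ elsewhere.

**Two identities.** For $w=F(q)\in D$ put
$$L_a=q_{a^+}+q_{a^-},\qquad S_a=L_{a-1}+L_{a+1},\qquad W_a(L)=L_a^5+(L_a+S_a)^5-S_a^5.$$
With $\psi_a(s)=s^5+(s+S_a)^5$, we have
$$E_a:=w_{a^+}-w_{a^-}=\psi_a(q_{a^+})-\psi_a(q_{a^-}).$$
So $|E_a|\le W_a$, with $E_a=-W_a$ on $D_{a^+}$ and $E_a=W_a$ on $D_{a^-}$.

Along an SRBM put $y_a=Y_{a^+}+Y_{a^-}$. The Brownian motion $B_{a^+}-B_{a^-}$ has variance parameter $8$, so Itô's formula gives
$$W_a\,dy_a=4\,dt+E_a\,d(B_{a^+}-B_{a^-})-\tfrac12\,d(E_a^2).\tag{16}$$
Also, as $w\to x_*$,
$$w_{a^+}+w_{a^-}-w_{a^0}=(q_{a^0}+L_a)^5-q_{a^0}^5+O(|L|^5)=5L_a+o(|L|).\tag{17}$$
While $q_{a^0}>0$, the finite variation part of the left side of (17) is $y_a$.

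**A trapping region.** Consider the differential equations
$$5W_a(L)\dot L_a=4.\tag{18}$$
Put $s(t)=(c_*t)^{1/6}$, where $24/(5c_*)=32.5$, and let $z=L/s$. Under (18), $\dot z_a$ has the sign of $32.5-z_aW_a(z)$. Let $\mathcal B$ be the box
$$1\le z_0,z_2\le2,\qquad \tfrac1{10}\le z_1,z_3\le\tfrac12.$$
The function $z_aW_a(z)$ increases in $z_a$ and in $z_{a-1}+z_{a+1}$. On the faces of $\mathcal B$ we therefore have:

| Face | Sum of neighbours | $z_aW_a(z)$ |
|---|---|---|
| $a$ even, $z_a=1$ | $\le1$ | $\le32$ |
| $a$ even, $z_a=2$ | $\ge0$ | $\ge128$ |
| $a$ odd, $z_a=1/10$ | $\le4$ | $<14$ |
| $a$ odd, $z_a=1/2$ | $\ge2$ | $>32.8$ |

So the flow of $z$ points strictly into $\mathcal B$ on every face.

**The SRBM stays in this region.** Fix $z^*$ in the interior of $\mathcal B$, and let $0<t_0<t_1/2$. Start an SRBM at time $t_0$ from the interior point $x(t_0)$ given by $q_{a^0}=1$ and $q_{a^\pm}=s(t_0)z_a^*/2$. Let $\tau$ be the first time at which $t=t_1$, or $L/s$ hits $\partial\mathcal B$, or some $q_{a^0}$ leaves $(1/2,2)$.

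Up to $\tau$ we have $|E_a|\le Ct^{5/6}$. By Doob's inequality on dyadic intervals, with probability at least $1-Ct_1^{1/3}$ the bounds
$$|B_t-B_{t_0}|\le t^{1/3},\qquad\Big|\int_{t_0}^tE_a\,d(B_{a^+}-B_{a^-})\Big|\le t^{7/6}$$
hold for all $a$ and all $t\in[t_0,\tau]$. Work on this event.

By (17), $y_a(t)\le Ct^{1/6}$, and hence $|X_t-x_*|\le Ct^{1/6}$. For small $t_1$, the third stopping condition therefore does not occur. For $t_0\le t'\le t\le\tau$, (16) and (17) give
$$\int_{t'}^tW_a\,dy_a=4(t-t')+o(t),\qquad y_a(t)-y_a(t')=5\big(L_a(t)-L_a(t')\big)+o(t^{1/6}),\tag{19}$$
with errors uniform as $t_1\to0$.

Suppose that $L/s$ hits $\partial\mathcal B$ at $\tau$ for a sequence of such sample paths with $t_1\to0$. Consider $\tau^{-1/6}L(\tau t)$ and $\tau^{-1/6}y(\tau t)$ on $[(t_0/\tau)\vee\frac12,\,1]$. The rescaled $W_a$ are bounded above and away from zero. By (19), these functions are Lipschitz up to vanishing errors, and a subsequential limit solves (18).

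The limiting interval is nondegenerate, because $z^*$ is interior. The limiting $z$ stays in $\mathcal B$ and ends on its boundary. This contradicts the strict inward direction.

So we can fix $t_1$ such that, for every $t_0<t_1/2$, with probability at least $3/4$ the ratio $L/s$ stays in $\mathcal B$ throughout $[t_0,t_1]$. Shift the starting time to $0$ and let $t_0\to0$. By compactness we obtain an SRBM from $x_*$ for which
$$\mathbb P\big(L_0-L_1\ge\tfrac12s(t_1/2)\text{ at time }t_1/2\big)\ge\tfrac34.$$
The symmetry $a\mapsto1-a$ preserves the network and $x_*$, and exchanges $L_0$ with $L_1$. It therefore gives a second SRBM from $x_*$ with a different law.

**Failure of convergence.** Each of these two laws is a limit of SRBM laws started at interior points tending to $x_*$. By Theorem 2 and a diagonal argument, each is the limit of $\hat W^r$ for some deterministic initial states with $\hat N^r(0)\to\Delta(x_*)$. Alternating between the two choices gives a sequence that does not converge in law. ∎
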